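\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}}
\def\B{\mathbb{B}} \def\SS{\mathbb{S}}
\def\z{\zeta} \def\l{\lambda} \def\w{\omega} \def\g{\gamma} \def\d{\delta}
\def\e{\epsilon} \def\de{\partial} \def\G{\Gamma} \def\O{\Omega}
\def\EE{\mathcal{E}} \def\MM{\mathcal{M}} \def\LL{\mathcal{L}}
\def\Re{\operatorname{Re}} \def\Im{\operatorname{Im}}

\title{Doubly Connected Free Boundaries and the Critical Catenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical catenoid is the only embedded free boundary minimal
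annulus in the unit ball of $\R^3$, as conjectured by Fraser and Li. We also
show that the Alt-Caffarelli cone is the only homogeneous one-phase solution in
$\R^3$ whose positive phase is a cone over a smooth ring. Both statements come
from a theorem on overdetermined problems in ring domains of the sphere and the
plane: such a ring is rotationally symmetric or is given by elliptic functions.
The proof attaches a linear equation to the ring by conformal mapping, uses a
flux balance to show that its spectrum is real, and counts the spectral gaps.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase free boundary problem of Alt and Caffarelli \cite{AC} asks for a
function $W\ge0$ that is harmonic where it is positive and satisfies
$|\nabla W|=1$ on $\de\{W>0\}$. Its singularities are modeled on solutions
that are homogeneous of degree one. In $\R^3$ such a solution is determined by
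its restriction $u$ to the unit sphere, which satisfies
\begin{equation}\label{eq:sphere}
\Delta u+2u=0,\quad u>0\quad\text{in }\O\subset\SS^2,\qquad
u=0,\quad|\nabla u|=1\quad\text{on }\de\O .
\end{equation}
A hemisphere gives the half-space solution. A certain band around the equator
gives the rotationally symmetric cone of \cite{AC}. Hines, Kolesar and McGrath
\cite{HKM} have found other examples, with more boundary curves. The
question in this paper is what $\O$ can be when it is doubly connected.

The same question is well known in the theory of minimal surfaces. A compact
minimal surface in the unit ball $\B\subset\R^3$ is a \emph{free boundary
minimal surface} if its boundary lies on $\de\B$ and it meets $\de\B$
orthogonally. Its support function, viewed on the sphere through the Gauss map,
satisfies the equation and the boundary conditions in \eqref{eq:sphere}; see
\cite{So,NP}. The band of Alt and Caffarelli corresponds to the \emph{critical
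catenoid}, the piece of a catenoid that meets $\de\B$ orthogonally. Nitsche
\cite{Ni} showed that free boundary minimal disks are flat, and raised the
matter of annuli. Fraser and Li \cite{FL} conjectured the following statement,
which is the free boundary counterpart of the Lawson conjecture proved by
Brendle \cite{Br}.

\begin{theorem}\label{thm:catenoid}
Every smooth, compact, embedded free boundary minimal annulus in $\B$ is
congruent to the critical catenoid.
\end{theorem}

\begin{theorem}\label{thm:cone}
If \eqref{eq:sphere} has a solution on a smooth, doubly connected domain $\O$,
then up to rotation it is the solution of Alt and Caffarelli.
\end{theorem}

The earlier results that we know of require an additional hypothesis. Fraser
and Schoen \cite{FS} proved uniqueness when the first Steklov eigenvalue is
$1$. McGrath \cite{McG}, Kusner and McGrath \cite{KuM} and Seo \cite{Se}
verified that condition under various symmetry assumptions. Espinar and
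Mar\'{\i}n \cite{EM} treated support functions with infinitely many maximum
points. Embeddedness cannot be dropped: Fern\'andez, Hauswirth and Mira
\cite{FHM} and Kapouleas and McGrath \cite{KaM} constructed non-rotational
immersed annuli.

Our task is therefore to produce symmetry from topology alone. The argument
permits different values of $|\nabla u|$ on the two boundary curves, and it
applies to Serrin's problem in the plane as well.

\begin{theorem}\label{thm:rings}
Let $\O$ be a smooth, bounded, doubly connected domain in $\SS^2$ or in
$\R^2$. Let $u>0$ solve $\Delta u+2u=0$ in the first case and $\Delta u+2=0$
in the second. Suppose that $u=0$ on $\de\O$ and that $|\nabla u|$ is constant
on each boundary curve. Then either

a) $\O$ and $u$ are rotationally symmetric, or

b) $\O$ and $u$ are invariant under a dihedral group of order $2n$, $n\ge2$,
and the conformal covering of $\O$ by a strip has Schwarzian derivative
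$-4\wp(\z-\z_0)+\text{const}$, with $\wp$ a Weierstrass function.
\end{theorem}

Case (b) does occur. Agostiniani, Borghini and Mazzieri \cite{ABM} found
non-radial planar rings by bifurcation. Cerezo, Fern\'andez and Mira
\cite{CFM} showed that planar Serrin rings are algebro-geometric, so that they
fall into a sequence of levels of increasing complexity. They constructed
dihedral examples at the first, elliptic level, and asked whether these
account for all rings with zero Dirichlet data. Theorem \ref{thm:rings} shows
that every such ring is at most elliptic. We do not carry out the remaining
finite-dimensional comparison with their family; see Section \ref{sec:final}.

Our argument loosely resembles one that Jerison and Kamburov \cite{JK} use for planar
one-phase solutions. In both, a topological hypothesis provides a global conformal
coordinate, in which the nonlinear free boundary condition can be studied
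through a linear problem. What the linear problem cannot see is supplied by a
\emph{flux balance}, the divergence theorem combined with the condition
$|\nabla u|=\text{const}$. In \cite{JK} the linear problem is a Dirichlet
problem for the logarithm of the derivative of the conformal map. Here it is
Hill's equation, with the Schwarzian derivative as potential. That potential
is complex, but a weighted flux balance (Lemma \ref{lem:flux}) forces the
spectrum to be real. Reflecting solutions in the two boundary curves in
succession then gives a meromorphic function $R$ with at most four zeros and
poles, and with $|R|=1$ on the spectral gaps. Counting the solutions of $R=1$
leaves room for one gap at most.

Several ingredients have precedents. Boundary reflection matrices go back to
Sklyanin \cite{Sk}, and Kilian and Smith \cite{KS} used them to prove finite
type for the sinh-Gordon equation on an annulus. A second order linear
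equation is attached to Serrin rings in \cite{ABKT}. The weight $u$ in the
flux balance is in the spirit of Weinberger \cite{We}, the use of a slit
spectral plane follows Marchenko and Ostrovskii \cite{MO}, and G\'erard and
Kappeler \cite{GK} classified Benjamin-Ono waves by showing that they have one
gap. The passage from one gap to $\wp$ is Hochstadt's \cite{Ho}. The last
step, from dihedral symmetry to the catenoid, is the argument of
\cite{McG,Se}. We believe the flux balance and the gap count to be new.

Section \ref{sec:main} states the general classification and the results we
quote. Section \ref{sec:linear} sets up the linear problem, Section
\ref{sec:double} constructs $R$, and Section \ref{sec:count} counts the gaps.
The theorems are proved in Section \ref{sec:rigid}. Section \ref{sec:final}
contains an example and some questions.

\section{Main classification result}\label{sec:main}

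Throughout, $K\in\{0,1\}$ and $b=1-K$. The model surface is $\R^2$ if $K=0$
and $\SS^2$ if $K=1$.

\begin{definition}\label{def:ring}
A \emph{ring solution} consists of a compact annulus $\Sigma$ with boundary
circles $\G_0,\G_1$, a smooth immersion $N$ of $\Sigma$ into the model
surface, and a smooth function $u$ on $\Sigma$ such that, in the metric
induced by $N$,
\[
\Delta u+2Ku+2b=0,\quad u>0\quad\text{in the interior},\qquad
u=0,\quad|\nabla u|=c_j\quad\text{on }\G_j,
\]
with constants $c_0,c_1>0$. If $K=1$ we also require $N$ to be injective on
each $\G_j$.
\end{definition}

Choose a conformal coordinate $\z=x+iy$ in which $\Sigma$ is the strip
$0\le y\le T$ modulo $x\mapsto x+\ell$, with $\G_0=\{y=0\}$. Write the metric
as $e^{2\w}|d\z|^2$, so that $4\w_{\z\bar\z}=-Ke^{2\w}$. The function
\[
U=\w_{\z\z}-\w_\z^2
\]
is holomorphic. It is half the Schwarzian derivative of $G$, the map $N$
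written in a suitably oriented Euclidean or stereographic coordinate.

\begin{theorem}\label{thm:main}
For every ring solution one of the following holds.

a) $\w$ and $u$ are independent of $x$.

b) $U=-2\wp(\z-\z_0)+C$, where $C\in\R$ and $\wp$ has a rectangular lattice
with least real period $\ell/n$, $n\ge2$. Both $\w$ and $u$ are invariant
under $x\mapsto x+\ell/n$ and $x\mapsto2\Re\z_0-x$.
\end{theorem}

We quote two theorems about minimal surfaces. On a free boundary minimal
surface the coordinate functions are Steklov eigenfunctions with eigenvalue
$1$, so the first nonzero Steklov eigenvalue satisfies $\sigma_1\le1$. By
Courant's theorem, an eigenfunction for $\sigma_1$ has exactly two nodal
domains.

\begin{theorem}[Lima and Menezes \cite{LM}]\label{thm:LM}
On a compact, embedded free boundary minimal surface in $\B$ other than a flat
disk, the sets $\{f>0\}$ and $\{f<0\}$ are connected for every nonzero linear
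function $f$.
\end{theorem}

\begin{theorem}[Fraser and Schoen \cite{FS}]\label{thm:FS}
An immersed free boundary minimal annulus in $\B$ with $\sigma_1=1$ is
congruent to the critical catenoid.
\end{theorem}

We also use classical facts about a simple closed curve in $\SS^2$ whose
geodesic curvature never vanishes. It is strictly convex and lies in an open
hemisphere. Its polar curve, traced by its unit normal, is again simple and
strictly convex. The length of each of the two curves is the total curvature
of the other, which is less than $2\pi$ by the Gauss-Bonnet formula.

\section{A linear problem for the free boundary}\label{sec:linear}

Set $\e_0=-1$, $\e_1=1$ and $\g_j=\e_jc_j$. The geodesic curvature of $\G_j$
with respect to the inner normal is $\kappa=\e_je^{-\w}\w_y$.

\begin{lemma}\label{lem:bc}
After a dilation of $\z$, we have $u_{\z\z}-2\w_\z u_\z=1/2$ in $\Sigma$, and
\begin{equation}\label{eq:bc}
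\g_j\w_y=be^{\w}-e^{-\w},\quad\text{that is,}\quad
c_j\kappa=b-e^{-2\w}\qquad\text{on }\G_j .
\end{equation}
\end{lemma}

\begin{proof}
The equation for $u$ implies that $Q=u_{\z\z}-2\w_\z u_\z$ is holomorphic. On
$\G_j$ the Hessian of $u$ is diagonal in the tangent and normal directions,
with entries $-c_j\kappa$ and $c_j\kappa-2b$. Hence
$2Q=e^{2\w}(b-c_j\kappa)$ is real on $\de\Sigma$, and so it is a real constant
$a$. Since $\int_{\de\Sigma}\kappa\,ds=-K\,\mathrm{Area}(\Sigma)$, we have
$c_j\kappa<b$ somewhere. Thus $a>0$, and a dilation makes $a=1$.
\end{proof}

For $\l\in\C$, let $V_\l$ be the two-dimensional space of holomorphic
solutions on the strip of
\begin{equation}\label{eq:hill}
\psi''+(U+\l)\psi=0 .
\end{equation}
The monodromy $\MM(\l)\psi=\psi(\cdot+\ell)$ has determinant $1$, and its
trace $D(\l)$ is entire. An eigenvector of $\MM(\l)$ is a \emph{Floquet
solution} and its eigenvalue $\mu$ is the \emph{multiplier}. The space $V_0$
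is spanned by $(G')^{-1/2}$ and $G(G')^{-1/2}$, and $G$ is periodic. Therefore
\begin{equation}\label{eq:M0}
\MM(0)=\pm I .
\end{equation}

To $\psi\in V_\l$ we associate
\[
v=e^{\w/2}\psi,\qquad w=e^{-\w/2}(\psi'+\w_\z\psi).
\]
Then
\begin{equation}\label{eq:system}
\begin{aligned}
v_\z&=e^\w w-\tfrac12\w_\z v, &\qquad v_{\bar\z}&=\tfrac12\w_{\bar\z}v,\\
w_\z&=-\l e^{-\w}v+\tfrac12\w_\z w, &
w_{\bar\z}&=-\tfrac K4e^\w v-\tfrac12\w_{\bar\z}w .
\end{aligned}
\end{equation}
By \eqref{eq:bc}, along $\G_j$ and with $\g=\g_j$, equation \eqref{eq:hill}
is equivalent to
\begin{equation}\label{eq:xsystem}
\binom vw_x=(e^\w A+e^{-\w}B)\binom vw,\quad
A=\begin{pmatrix}\frac{ib}{2\g}&1\\[2pt]-\frac K4&-\frac{ib}{2\g}\end{pmatrix},
\quad
B=\begin{pmatrix}-\frac{i}{2\g}&0\\[2pt]-\l&\frac{i}{2\g}\end{pmatrix}.
\end{equation}
The free boundary condition is now expressed by the fact that $A$ and $B$ are
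constant. Put
\[
\d_j(\l)=c_j^2\l^2-b\l-K/4 .
\]
The roots of $\d_j$ are $0$ and $1/c_j^2$ if $K=0$, and $\pm1/(2c_j)$ if
$K=1$.

\begin{lemma}[Reflection]\label{lem:J}
There are antilinear maps $J_j:V_\l\to V_{\bar\l}$ such that the pair
$(\tilde v,\tilde w)$ associated to $J_j\psi$ satisfies
\begin{equation}\label{eq:J}
\binom{\bar{\tilde v}}{\bar{\tilde w}}=S_j\binom vw\quad\text{on }\G_j,
\qquad
S_j=\begin{pmatrix}i\g_j\l&1\\-b\l-\frac K4&i\g_j\l\end{pmatrix}.
\end{equation}
They commute with the monodromy, and $J_j^2=\d_j(\l)$ on $V_\l$. On $V_0$ we
have $J_0=J_1$, and $\tilde v=\bar w$ on the whole strip.
\end{lemma}

\begin{proof}
Let a star denote the replacement of $i$ by $-i$ in a matrix, with $\l$ left
unchanged. Multiplying out gives
\[
S_jA=A^*S_j,\qquad S_jB=B^*S_j,\qquad S_j^*S_j=\d_jI .
\]
So the complex conjugate of $S_j\binom vw$ solves \eqref{eq:xsystem} with
parameter $\bar\l$. This defines $J_j$ and gives its first two properties. If
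$\l=0$, then $(\bar w,-\frac K4\bar v)$ solves all four equations
\eqref{eq:system}, which proves the last assertion.
\end{proof}

If $\psi$ is a Floquet solution with $|\mu|=1$, then $\psi\,J_j\psi$ is
holomorphic and periodic. Hence
\[
\EE_j(\psi)=i\e_j\int_0^\ell\psi\,J_j\psi\,dx
\]
does not depend on the horizontal line of integration. The next lemma is the
only place where the positivity of $u$ is used.

\begin{lemma}[Flux Balance]\label{lem:flux}
Let $\psi\in V_\l$ be a Floquet solution with $|\mu|=1$, and let
$F=|w|^2-\frac K4|v|^2$. Then
\begin{equation}\label{eq:E}
\EE_j(\psi)=\int_{\G_j}\big(c_jF+\e_jb\Im(w\bar v)\big)\,ds ,
\end{equation}
and
\begin{equation}\label{eq:flux}
\EE_0(\psi)+\EE_1(\psi)=4|\l|^2\int_\Sigma u\,e^{-4\w}|v|^2\,dA .
\end{equation}
In particular, the sum is positive if $\l\ne0$.
\end{lemma}

\begin{proof}
All Hermitian expressions in $v,w$ are periodic. From \eqref{eq:system},
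\begin{equation}\label{eq:first}
(|v|^2)_\z=e^\w w\bar v,\qquad
(|w|^2)_\z=-\l e^{-\w}v\bar w-\tfrac K4e^\w w\bar v ,
\end{equation}
and
\[
(e^\w w\bar v)_{\bar\z}=e^{2\w}F,\qquad
(e^{-\w}v\bar w)_{\bar\z}=-\bar\l e^{-2\w}|v|^2 .
\]
In terms of the Laplacian of the metric, this says
\[
\Delta|v|^2=4F,\qquad\Delta F+2KF=4|\l|^2e^{-4\w}|v|^2 .
\]
Green's formula and the boundary conditions on $u$ give
\[
\int_\Sigma u(\Delta F+2KF)\,dA=\sum_j\int_{\G_j}c_jF\,ds-2b\int_\Sigma F\,dA .
\]
Since $\de_y|v|^2=-2e^\w\Im(w\bar v)$, the divergence theorem gives
$-2\int_\Sigma F\,dA=\sum_j\e_j\int_{\G_j}\Im(w\bar v)\,ds$. Thus
\eqref{eq:flux} follows from \eqref{eq:E}.

To prove \eqref{eq:E}, we compute from \eqref{eq:xsystem} and \eqref{eq:J}
that on $\G_j$,
\[
\g_j(v\bar w)_x=e^\w(\g_jF+ib\,v\bar w)-i\,\psi\,J_j\psi .
\]
Integrate over a period. The term $\Re(e^\w v\bar w)=\frac12(|v|^2)_x$ has
integral zero, and \eqref{eq:E} remains.
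\end{proof}

\begin{prop}[Bands and gaps]\label{prop:bands}
The function $D$ is real on $\R$, and $D(\l)\in[-2,2]$ only for real $\l$. The
closure of $\{\l\in\R:|D(\l)|>2\}$ is a set
\[
E=(-\infty,e_0]\cup[e_1,e_2]\cup\dots\cup[e_{2g-1},e_{2g}],\qquad
e_0<e_1<\dots<e_{2g},
\]
with $g\ge0$ finite. The $e_k$ are simple zeros of $D^2-4$. All other zeros
are double and lie in $\R\setminus E$, and $\MM=\pm I$ at each of them. Finally,
$D'\ne0$ at real points where $|D|<2$, $\d_j>0$ in the interior of $E$, and
$0\notin E$.
\end{prop}

We call the components of $E$ the \emph{gaps}, the points $e_k$ the
\emph{edges}, and the components of $\R\setminus E$ the \emph{bands}.

\begin{proof}
\emph{Step 1.} Since $J_j$ is invertible where $\d_j\ne0$, we have
$D(\bar\l)=\overline{D(\l)}$. Suppose that $D(\l)\in[-2,2]$. Take a Floquet
solution $\psi$, so that $|\mu|=1$, and let $\tilde\psi=J_j\psi$. The periodic
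function $\psi\tilde\psi'-\psi'\tilde\psi$ has derivative
$(\l-\bar\l)\psi\tilde\psi$. If $\l$ is not real, it follows that
$\EE_0=\EE_1=0$, contrary to Lemma \ref{lem:flux}.

So $D^{-1}([-2,2])$ has no branches leaving the real axis. By the local normal
form of a holomorphic function, $D'\neq0$ at real points where $|D|<2$. For
the same reason, the zeros of $D^2-4$ have order at most two, and $|D|<2$ on
both sides of a double zero. By \eqref{eq:M0}, $\l=0$ is a double zero, so
$0\notin E$.

\emph{Step 2.} Let $\l$ be real with $|D(\l)|>2$. The two multipliers are real
and distinct, so each Floquet solution satisfies $J_j\psi=\alpha_j\psi$. Then
$|\alpha_j|^2=\d_j$. As the roots of $\d_j$ are simple, $\d_j>0$ in the interior
of $E$. Moreover,
\begin{equation}\label{eq:circle}
w+i\g_j\l v=\bar\alpha_j\bar v,\qquad |w+i\g_j\l v|^2=\d_j|v|^2
\qquad\text{on }\G_j .
\end{equation}

We claim that this is impossible for large positive $\l$. On the segment $x=0$
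put $h=|\psi'|^2+\l|\psi|^2$ and
$I=\Re(\bar\psi\psi_y)=-\Im(\bar\psi\psi')$. Expanding the square in
\eqref{eq:circle} gives $|I|\le Ch/\l$ at $y=0$ and at $y=T$. On the other
hand, $\psi_{yy}=(U+\l)\psi$, so $I_y\ge h/2$ and $|h_y|\le C\sqrt\l\,h$ for
large $\l$. Hence
\[
\frac{h(0)+h(T)}{C\sqrt\l}\le\frac12\int_0^Th\,dy\le\frac{C(h(0)+h(T))}{\l},
\]
which fails for large $\l$. Since $D\to+\infty$ as $\l\to-\infty$, the set $E$
has the stated form.

\emph{Step 3.} Near a point of a band, including a double zero, Step 1 shows
that a multiplier $\mu(\l)$ can be chosen analytic, with
$\dot\mu=d\mu/d\l\ne0$. A corresponding nonzero Floquet solution $\psi$ can be
chosen analytic as well. For any Floquet solution $\tilde\psi\in V_\l$ with
multiplier $1/\mu$, integrate
$(\tilde\psi\dot\psi'-\tilde\psi'\dot\psi)'=-\psi\tilde\psi$ over a period to
obtain
\begin{equation}\label{eq:dot}
\frac{\dot\mu}{\mu}\,(\tilde\psi\psi'-\tilde\psi'\psi)
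=-\int_0^\ell\psi\tilde\psi\,dx .
\end{equation}
Suppose that $\MM\ne\pm I$ at a double zero $\l$. Then every Floquet solution
is a multiple of $\psi$, including $J_0\psi$ and $J_1\psi$. By \eqref{eq:dot},
$\EE_0=\EE_1=0$. Lemma \ref{lem:flux} forces $\l=0$, which contradicts
\eqref{eq:M0}.
\end{proof}

\section{The double reflection}\label{sec:double}

The map $\LL(\l)=-J_1J_0$ is a linear operator on $V_\l$ that commutes with
$\MM(\l)$. In terms of Cauchy data at $\z=0$, it is a product of polynomial
matrices and transfer matrices along the segment $x=0$. It is therefore entire
in $\l$, with
\[
\|\LL(\l)\|\le Ce^{C\sqrt{|\l|}},\qquad\det\LL=\d_0\d_1 .
\]
For $\Im\l>0$ there are Floquet solutions $\psi_+$ with $|\mu|<1$ and $\psi_-$
with $|\mu|>1$. Let $\nu_\pm$ be the eigenvalues of $\LL$ on $\psi_\pm$, and
define
\[
r=\frac{\nu_+}{\d_1},\qquad
R=\frac{\nu_+}{\nu_-}=\frac{\nu_+^2}{\d_0\d_1}=r^2\,\frac{\d_1}{\d_0}.
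\]

\begin{lemma}\label{lem:R}
The functions $r$ and $R$ extend meromorphically to $\Lambda=\C\setminus E$
and are real on the bands. They have the following properties.

a) $R$ is continuous up to each side of $E$, with $|R|=1$ there, and $R=\pm1$
at the edges.

b) $r(0)=-1$ and $R(0)=1$. If $K=1$, then also $R'(0)=0$.

c) $r>0$ for large positive $\l$.

d) The zeros and poles of $R$ in $\Lambda$ are roots of $\d_0\d_1$, and the
absolute value of the order of $R$ is at most the multiplicity of the root. Let
$Z$ and $P$ be the numbers of zeros and poles, with multiplicity, and let $s$
be the number of edges of finite gaps at which $R=-1$. Then
\begin{equation}\label{eq:ZPs}
Z+P+s\le2+2K .
\end{equation}
\end{lemma}

\begin{proof}
Near a real point $\l_*$, the multipliers are power series in
$t=(\l-\l_*)^{1/2}$, and the Floquet lines are meromorphic in $t$. The
eigenvalues $\nu_\pm$ are bounded, so they are power series in $t$ too. In
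particular, they are continuous up to $\R$.

Let $\l$ be a point of a band with $\l\ne0$ and $\d_1\neq0$, and let
$\psi=\psi_+$. Applying $J_1$ to $\LL\psi=r\d_1\psi$ gives
$J_0\psi=-\bar r\,J_1\psi$, so $\EE_0=\bar r\,\EE_1$. By Lemma \ref{lem:flux},
$\EE_1\ne0$, the number $r$ is real, and
\begin{equation}\label{eq:r}
r=\frac{\EE_0}{\EE_1},\qquad
(1+r)\,\EE_1=4\l^2\int_\Sigma ue^{-4\w}|v|^2\,dA .
\end{equation}
By Schwarz reflection, $\nu_+$ and $\nu_-$ extend holomorphically to $\Lambda$,
with product $\d_0\d_1$. This gives the extension of $r$ and $R$ and the first
sentence of (d).

Inside a gap, $J_j\psi_\pm=\alpha_j^\pm\psi_\pm$ with $|\alpha_j^\pm|^2=\d_j$.
Hence
\begin{equation}\label{eq:nugap}
\nu_\pm=-\d_1\,\overline{\alpha_0^\pm}\big/\overline{\alpha_1^\pm},
\end{equation}
and $|R|=1$. At an edge we have $\nu_\pm=f(\pm t)$ for a single power series
$f$. So $R=f(t)/f(-t)$ tends to $\pm1$, and the limit is $-1$ only if the edge
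is a root of $\d_0\d_1$. This proves (a).

For (b), suppose first that $K=1$. At $\l=0$ we have $\LL=-J_1^2=-\d_1I$, so
$r(0)=-1$. Since $J_1^2<0$ there, $\psi_+$ and $J_1\psi_+$ are independent, and
\eqref{eq:dot} shows that $\EE_1\neq0$ at $\l=0$. Now \eqref{eq:r} gives
$r=-1+O(\l^2)$. Since $\d_1/\d_0=1+O(\l^2)$, we get $R=1+O(\l^2)$.

If $K=0$, then $\LL(0)=-J_1^2=0$, so $H=-\LL/\d_1$ is holomorphic near $0$,
with $\det H(0)=1$. Also $J_1H=J_0$. At $\l=0$ this reads $J_1(H-I)=0$ with
$J_1\ne0$. So $1$ is an eigenvalue of $H(0)$, and then both eigenvalues are
$1$. Hence $r(0)=-1$ and $R(0)=1$.

The polynomial $\d_0\d_1$ has degree four. If $K=0$, two of its roots are at
$\l=0$, where $R=1$. This proves \eqref{eq:ZPs}.

Finally, on a band we have
$\int_{\G_j}|\psi'|^2dx=\int_{\G_j}(\l+\Re U)|\psi|^2dx$. For large $\l$ the
term $c_j|w|^2$ therefore dominates in \eqref{eq:E}. Both $\EE_j$ are
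positive, which proves (c).
\end{proof}

Let $\Theta$ be the continuous branch of $\frac12\arg R$ on the closed upper
half-plane, with the zeros and poles removed, that vanishes for large positive
$\l$. On the bands, $\Theta$ is locally constant with values in
$\frac\pi2\Z$. It increases by $k\pi/2$ when $\l$ moves to the left past a
point where $R$ has order $k$. We have
$\Theta=\arg r+\frac12\arg(\d_1/\d_0)$, and $\d_0$ and $\d_1$ each have exactly
one positive root. So parts (b) and (c) of the lemma give
\begin{equation}\label{eq:theta0}
\Theta(0)\in\pi+2\pi\Z .
\end{equation}

\begin{lemma}[The infinite gap]\label{lem:infinite}
As $\l\to\infty$ in $\Lambda$,
\begin{equation}\label{eq:asymp}
\log R=4T\sqrt\l+O(|\l|^{-1/2}),\qquad\Re\sqrt\l>0 .
\end{equation}
Moreover, $\Theta(e_0)\le2\pi$. If $K=0$, then $\Theta(e_0)=\pi$.
\end{lemma}

\begin{proof}
\emph{Step 1.} For large $|\l|$, regard $\log R$ as a function of $\sqrt\l$ in
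the right half-plane. It is real on the real axis and imaginary on the
imaginary axis. By reflection it is an odd holomorphic function near infinity.
Its real part is $O(|\l|^{1/2})$, because $R^{\pm1}=\nu_\pm^2/(\d_0\d_1)$.
Hence
\begin{equation}\label{eq:beta}
\log R=\beta\sqrt\l+O(|\l|^{-1/2})\quad\text{for some }\beta\in\R .
\end{equation}

\emph{Step 2.} For $\l<e_0$, the multipliers of $\psi_\pm$ are $e^{\mp k\ell}$
with $k=k(\l)>0$, and $k\to0$ as $\l\to e_0$. As $\l\to-\infty$, the Riccati
equation for $\psi'/\psi$ on horizontal lines gives the standard estimate
\begin{equation}\label{eq:wkb}
\psi_\pm'/\psi_\pm=\mp\sqrt{|\l|}+O(|\l|^{-1/2}),
\end{equation}
uniformly on the strip. In particular, $k=\sqrt{|\l|}+o(1)$. For very negative
$\l$, the periodic functions $e^{\pm k\z}\psi_\pm$ thus have no zeros and have
winding number zero along horizontal lines.

By \eqref{eq:circle}, $\psi_\pm$ cannot vanish on the boundary of the strip,
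since $v=0$ would imply $w=0$. By the argument principle, the two properties
just stated persist for all $\l<e_0$. Thus
\[
\psi_+/\psi_-=e^{-2k\z+f(\z)}
\]
with $f$ holomorphic and periodic.

\emph{Step 3.} Put $p^\pm=w_\pm/v_\pm$. On $\G_j$, put $Y^\pm=p^\pm+i\g_j\l$.
By \eqref{eq:circle},
\[
|Y^\pm|=\sqrt{\d_j},\qquad
\overline{\alpha_j^\pm}=Y^\pm\,\psi_\pm/\bar\psi_\pm .
\]
Since $\psi_+$ and $\psi_-$ are independent, $Y^+\ne Y^-$ at every point. We
can therefore define continuous functions with values in $(0,2\pi)$ by
\[
\phi_0=\arg(Y^+/Y^-)\quad\text{on }\G_0,\qquad
\phi_1=\arg(Y^-/Y^+)\quad\text{on }\G_1 .
\]
By \eqref{eq:wkb},
$Y^+/Y^-=1-2ie^{-\w}/(\g_j\sqrt{|\l|})+O(1/|\l|)$. Since $\g_0<0<\g_1$, both
$\phi_j$ tend to $0$ as $\l\to-\infty$.

On $\G_j$, the argument of the constant
$\overline{\alpha_j^+}\big/\overline{\alpha_j^-}$ is
$-\e_j\phi_j-4ky+2\Im f$. We average this in $x$, writing
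$\langle\cdot\rangle$ for the mean. By Cauchy's theorem $\langle f\rangle$ is
the same on both lines, so \eqref{eq:nugap} yields
\begin{equation}\label{eq:theta}
2\Theta(\l)=4kT+\langle\phi_0\rangle+\langle\phi_1\rangle
\end{equation}
up to an integer multiple of $2\pi$. That integer does not depend on $\l$.
Letting $\l\to-\infty$ and comparing with \eqref{eq:beta}, we find that
$\beta=4T$ and that the integer is zero. Letting $\l\to e_0$ gives
$\Theta(e_0)\le2\pi$.

\emph{Step 4.} Let $K=0$. Since $e_0<0$, we have $\d_j>c_j^2\l^2$ for
$\l\le e_0$. So the circle $|p+i\g_j\l|^2=\d_j$ surrounds $p=0$. At $\l=e_0$
the two Floquet lines merge into one, which is invariant under $J_j$. Hence
\eqref{eq:circle} and the absence of zeros of $\psi_\pm$ hold there too.

The functions $e^\w p^\pm=\psi_\pm'/\psi_\pm+\w_\z$ are holomorphic, because
$\w$ is harmonic. They are periodic, do not vanish on the boundary, and have no
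zeros for very negative $\l$. So they have no zeros for any $\l\le e_0$. Let
$\chi$ be the continuous branch of $\arg(p^-/p^+)$ that tends to $\pi$ as
$\l\to-\infty$.

For $\l<e_0$, on either boundary line, $p^+$ and $p^-$ are distinct points of
a circle around the origin. Hence $0<\chi<2\pi$ there, and $\chi$ is the angle
that the counterclockwise arc from $p^+$ to $p^-$ subtends at the origin. At
the center of the circle, the same arc subtends $\phi_1$ on $\G_1$ and
$2\pi-\phi_0$ on $\G_0$. At $\l=e_0$ we have $p^+=p^-$, so $\chi$ is constant
on the strip, equal to $0$ or $2\pi$. Accordingly $(\phi_0,\phi_1)$ tends to
$(2\pi,0)$ or to $(0,2\pi)$. In both cases \eqref{eq:theta} gives
$\Theta(e_0)=\pi$.
\end{proof}

\section{Counting the gaps}\label{sec:count}

Call an edge $e$ \emph{low} if $R(e)=1$ and $R<1$ on the adjacent band near
$e$. Let $m$ be the number of solutions of $R=1$ in $\Lambda$, with
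multiplicity, increased by one if $e_0$ is low.

\begin{lemma}[Counting]\label{lem:count}
The number of solutions of $R=1$ in $\Lambda$ plus the number of low edges is
at most $Z$. Furthermore,
\begin{equation}\label{eq:count}
g+m\le\frac{Z+P+s}2+\frac{\Theta(e_0)}\pi .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:R}(a) and \eqref{eq:asymp}, the set $\{|R|\le\rho\}$ is a
compact subset of $\Lambda$ for each $\rho<1$. Hence $R$ takes every value
$\tau$ with $|\tau|<1$ exactly $Z$ times. We count these solutions for $\tau$
close to $1$.

A solution of $R=1$ in $\Lambda$ contributes as many nearby solutions as its
multiplicity. Near a low edge $e$, use the variable $t=(\pm(\l-e))^{1/2}$ that
is positive on the band, so that $\Lambda$ corresponds to $\Re t>0$. Then
$\log R$ is real for real $t$ and odd, with leading term $-Ct^j$, $C>0$. It
maps a small half-disk $\Re t>0$ onto a set that contains all points of the
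left half-plane near $0$. So each low edge contributes at least one solution.
This proves the first assertion.

Now take $\tau=(1-\eta)e^{i\theta}$, with $\theta>0$ small and $\eta>0$ much
smaller. The function $\Theta$ is analytic and nonconstant on the upper side of
each open gap. Choose $\theta$ so that the points of
\[
\mathcal A=\pm\theta/2+\pi\Z
\]
are regular values. Let $n_i$ be the number of points of $(e_{2i-1},e_{2i})$
at which $\Theta\in\mathcal A$ and $\Theta'>0$. By the Cauchy-Riemann
equations, $|R|<1$ just above such a point. So $R$ takes one of the values
$\tau,\bar\tau$ just above it. Since $R(\bar\l)=\overline{R(\l)}$, the value
$\tau$ is taken just above or just below it. Therefore
\begin{equation}\label{eq:Zlower}
Z\ge m+\sum_{i=1}^gn_i .
\end{equation}

Let $W_i=\frac2\pi\big(\Theta(e_{2i-1})-\Theta(e_{2i})\big)$, and let $s_i$ be
the number of endpoints of this gap at which $R=-1$. Then $W_i$ is an integer
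with the parity of $s_i$. We claim that
\begin{equation}\label{eq:ni}
n_i\ge1-\tfrac12(W_i+s_i).
\end{equation}
There is nothing to prove if $W_i+s_i\ge2$, so assume that $W_i+s_i\le0$. If
$W_i=s_i=0$, then $\Theta$ leaves a multiple of $\pi$ and returns to it. For
small $\theta$ it crosses a point of $\mathcal A$ in both directions, and
$n_i\ge1$. Otherwise $|W_i|+s_i\ge2$, and $\Theta$ increases across the gap by
$|W_i|\pi/2$. It passes $|W_i|$ points of $\mathcal A$, so
$n_i\ge|W_i|\ge1+\frac12(|W_i|-s_i)$. This proves \eqref{eq:ni}.

Following $\Theta$ from $+\infty$ to $e_0$ gives
\[
\frac2\pi\,\Theta(e_0)=Z-P+\sum_iW_i .
\]
Together with \eqref{eq:Zlower} and \eqref{eq:ni}, this is \eqref{eq:count}.
\end{proof}

On the sphere we need one more piece of information. It comes from the
hypothesis that the boundary curves are simple.

\begin{lemma}[No negative gaps]\label{lem:negative}
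If $K=1$, there is no finite gap to the left of $0$.
\end{lemma}

\begin{proof}
Write $c=c_1$. By \eqref{eq:bc}, $\kappa=-e^{-2\w}/c$ never vanishes on $\G_1$.
So $N(\G_1)$ is strictly convex, and its length and total curvature satisfy
\begin{equation}\label{eq:2pi}
\int_{\G_1}e^\w\,dx<2\pi,\qquad\int_{\G_1}\frac{e^{-\w}}c\,dx<2\pi .
\end{equation}
Suppose that $e_1<0$. Since $\d_1>0$ inside the gaps, $e_1<-1/(2c)$. The
function $D$ decreases from the value $2$ at $e_0$ and has no critical points
where $|D|<2$. So $D(\l)=-2$ for some $\l\in(e_0,e_1]$.

The antilinear involution $J_1/\sqrt{\d_1}$ preserves the space of antiperiodic
solutions at this $\l$, and so it fixes a nonzero one. For that solution, on
$\G_1$, we have $v\ne0$ and
\[
Y:=p+ic\l=\sqrt{\d_1}\;\bar v/v,\qquad p=w/v .
\]
Since $v$ is antiperiodic, the increment $\Omega_Y$ of $\arg Y$ over a period
is an odd multiple of $2\pi$.

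The point $p$ moves on the circle with center $ic|\l|$ and radius
$(c^2\l^2-\frac14)^{1/2}$. This circle lies in the upper half-plane and
surrounds $i/2$. Hence $\Omega_Y$ is also the increment of the argument of
$(p-i/2)/(p+i/2)$. From \eqref{eq:xsystem} and $|Y|^2=\d_1$,
\[
p_x=\frac ic\,e^{-\w}Y-e^\w\big(p^2+\tfrac14\big),\qquad
p^2+\tfrac14=2iY\Im p .
\]
It follows that
\[
(\arg Y)_x=\frac{e^{-\w}}c-2e^\w\Im p<\frac{e^{-\w}}c,\qquad
\Big(\arg\frac{p-i/2}{p+i/2}\Big)_x=\frac{e^{-\w}}{2c\Im p}-e^\w>-e^\w .
\]
By \eqref{eq:2pi}, $|\Omega_Y|<2\pi$, a contradiction.
\end{proof}

\begin{prop}\label{prop:onegap}
We have $g\le1$. If $g=1$, then $e_0<0<e_1$.
\end{prop}

\begin{proof}
\emph{Case 1} ($K=0$). Since $R(0)=1$, we have $Z\ge m\ge1$. By
\eqref{eq:ZPs} and Lemma \ref{lem:infinite}, inequality \eqref{eq:count} reads
$g+m\le2$. So $g\le1$.

Suppose that no gap lies to the right of $0$. Then $\Theta(0)=\frac\pi2(Z-P)$,
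and \eqref{eq:theta0} with $Z\ge1$ forces $Z=2$. To the right of its largest
zero, $R$ passes from $0$ to $+\infty$. So $m\ge2$ and $g=0$.

\emph{Case 2} ($K=1$). In view of Lemma \ref{lem:negative}, we only have to
show that $g\le1$. By Lemma \ref{lem:R}(b), $Z\ge m\ge2$, and \eqref{eq:count}
gives
\[
g+m\le2+\Theta(e_0)/\pi .
\]
If $\Theta(e_0)<2\pi$, we are done. Assume therefore that $\Theta(e_0)=2\pi$,
so that $R(e_0)=1$. It suffices to prove that $m\ge3$.

There is no gap in $(e_0,0)$. By \eqref{eq:theta0}, the sum of the orders of
$R$ in this interval is congruent to $2$ modulo $4$. As $\d_0\d_1$ has two
negative roots, counted with multiplicity, the sum is $2$ or $-2$.

Suppose that the sum is $-2$. Then $Z\le2$, hence $Z=2$, and $R$ vanishes at
the largest root of $\d_0\d_1$, which lies in a band. To the right of that
root, $R=\nu_+^2/(\d_0\d_1)$ is positive. Either it reaches the value $1$
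within the band, or the band ends at a low edge. Together with the double
solution of $R=1$ at $\l=0$, this gives $Z\ge3$ by Lemma \ref{lem:count}, a
contradiction.

So the sum is $2$, and $R$ has a zero but no pole in $(e_0,0)$. Between $e_0$
and the first zero, $R$ is positive. Either it takes the value $1$ there, or
$e_0$ is low. In both cases $m\ge3$.
\end{proof}

\section{Rigidity of doubly connected solutions}\label{sec:rigid}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1.} We first identify $U$. By Proposition \ref{prop:bands},
\[
4-D^2=4f^2\prod_{k=0}^{2g}(\l-e_k),
\]
where $f$ is entire with simple zeros, and $\MM=\pm I$ at those zeros. Let
$M(\z,\l)$ be the matrix of $\MM(\l)$ in terms of the data
$(\psi(\z),\psi'(\z))$. Then $\Phi=M_{12}/f$ is entire in $\l$. We have the
standard estimates
\[
M_{12}=\frac{\sin(\ell\sqrt\l)}{\sqrt\l}\,(1+o(1)),\qquad
4-D^2=4\sin^2(\ell\sqrt\l)\,(1+o(1))
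\]
on the circles $|\l|=(j+\frac12)^2\pi^2/\ell^2$ as $j\to\infty$. They show
that $\Phi$ is a polynomial in $\l$ of degree $g$, monic after a choice of the
sign of $f$.

The matrix $M$ satisfies $M'=[\mathcal U,M]$ with
$\mathcal U=\left(\begin{smallmatrix}0&1\\-U-\l&0\end{smallmatrix}\right)$.
Thus $M_{12}'=M_{22}-M_{11}$ and $M_{12}''=-2(U+\l)M_{12}-2M_{21}$, whence
\begin{equation}\label{eq:Phi}
2\Phi\Phi''-\Phi'^2+4(U+\l)\Phi^2=4\prod_{k=0}^{2g}(\l-e_k).
\end{equation}
If $g=0$, this says that $U=-e_0$, a positive constant.

If $g=1$, write $\Phi=\l-\xi(\z)$ and $e_*=(e_0+e_1+e_2)/3$. The coefficient
of $\l^2$ in \eqref{eq:Phi} gives $U=2\xi-3e_*$. Setting $\l=\xi(\z)$ gives
$\xi'^2=-4\prod_k(\xi-e_k)$. A constant potential has no finite gap, so $\xi$
is not constant. Therefore
\[
U=-2\wp(\z-\z_0)-e_*,
\]
where $\wp$ has the real branch values $e_*-e_k$ and hence a rectangular
lattice. Its least real period is $\ell/n$ for some integer $n\geq1$.

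Equation \eqref{eq:hill} is now Lam\'e's equation. Its solutions are
meromorphic on $\C$, so its multipliers do not depend on $\z_0$. Classically,
the multipliers for the period $\ell/n$ are non-real and of modulus one
throughout the first band $(e_0,e_1)$; see \cite{MW}. This band contains $0$,
and $\MM(0)=\pm I$. Hence $n\ge2$.

\emph{Step 2.} Next we recover $\w$. For real $\l$ near $0$, let
$\varphi_\pm$ be $e^{\pm i\sqrt{\l-e_0}\,\z}$ if $g=0$, and the Floquet
solutions for the period $\ell/n$ if $g=1$. They are independent and can be
chosen continuous in $\l$. For small $\l\ne0$, their multipliers for the period
$\ell$ are non-real and conjugate, so $J_1\varphi_\pm\in\C\varphi_\mp$. By
continuity this also holds at $\l=0$.

At $\l=0$, \eqref{eq:first} shows that $\frac K4|v|^2+|w|^2$ is constant. The
constant is positive for at least one of $\varphi_\pm$. By Lemma \ref{lem:J},
this expression equals $e^\w(\frac K4|\psi|^2+|J_1\psi|^2)$. We conclude that
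\begin{equation}\label{eq:omega}
e^{-\w}=a_+|\varphi_+|^2+a_-|\varphi_-|^2
\end{equation}
with constants $a_\pm\ge0$.

If $g=0$, then $\w$ is independent of $x$. If $g=1$, then $|\varphi_\pm|$ have
period $\ell/n$. Moreover, with $x_0=\Re\z_0$, we have
$U(2x_0-\bar\z)=\overline{U(\z)}$. So $\overline{\varphi_\pm(2x_0-\bar\z)}$ is
a solution with the same multiplier as $\varphi_\pm$, and it is a unimodular
multiple of $\varphi_\pm$. By \eqref{eq:omega}, $\w$ has the stated
symmetries. These symmetries preserve the equation for $u$ and its Cauchy data
on $\de\Sigma$. By unique continuation, they preserve $u$.
\end{proof}

An isometry of $\Sigma$ is induced, through $N$, by an isometry of the model
surface. Theorem \ref{thm:rings} is therefore the case of Theorem
\ref{thm:main} in which $N$ is an inclusion. For the other two theorems we
pass to minimal surfaces.

\begin{prop}\label{prop:equal}
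For a ring solution with $K=1$ and $c_0=c_1=1$, the map
$X=\nabla u+uN:\Sigma\to\R^3$ parametrizes a critical catenoid.
\end{prop}

\begin{proof}
The differential of $X$ is $\nabla^2u+uI$. It is symmetric and trace-free, and
by Lemma \ref{lem:bc} it never vanishes. So $X$ is a conformal minimal
immersion with Gauss map $N$. On $\de\Sigma$, the vector $X=\nabla u$ has
length one, is tangent to the surface, and is normal to its boundary. Thus $X$
is a free boundary minimal annulus in $\B$. Also on $\de\Sigma$,
\begin{equation}\label{eq:Xx}
X_x=|\kappa|\,N_x ,
\end{equation}
and $X(\G_j)$ is the polar curve of $N(\G_j)$. In particular, it is simple and
strictly convex.

In either case of Theorem \ref{thm:main}, the solution is invariant under a
dihedral group of order $2n$ for some $n\ge2$. This group acts on $N$ and $X$
by orthogonal transformations. By Theorem \ref{thm:FS}, it suffices to rule
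out a first Steklov eigenfunction $f$ with $\sigma_1<1$. Such an $f$ is
orthogonal on $\de\Sigma$ to the constants and to the coordinates of $X$.

Consider one of the reflections in the group. It fixes two vertical segments,
which divide $\Sigma$ into halves, and it acts on $\R^3$ as the reflection in a
plane $e^\perp$. If the odd part of $f$ is not zero, it is a first
eigenfunction. By Courant's theorem it then has one sign on each half.

The function $X\cdot e$ also has one sign on the part of $\de\Sigma$ in each
half. Indeed, by convexity it vanishes on $\G_j$ only at the two fixed points.
Along a fixed segment, $N_x$ is a nonzero multiple of $e$, so by \eqref{eq:Xx},
$X_x\cdot e$ has the same sign at both ends of that segment. It follows that
the odd part of $f$ is not orthogonal to $X\cdot e$, a contradiction. Hence $f$
is even under every reflection, and so it has period $\ell/n$ in $x$.

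If $f$ changed sign on some $\G_j$, that circle would contain four points at
which the signs of $f$ alternate. Since the annulus is planar, the sets
$\{f>0\}$ and $\{f<0\}$ could not both be connected. So $f\ge0$ on one
boundary circle and $f\le0$ on the other.

Let $e_3$ be the axis of the rotation of order $n$. Each curve $X(\G_j)$ is
invariant under this rotation and lies in an open hemisphere. Averaging the
center of that hemisphere over the rotation group shows that $X\cdot e_3$ has a
strict sign on $\G_j$. The two signs are opposite, because $X\cdot e_3$ has
mean zero on $\de\Sigma$. Thus $f$ is not orthogonal to $X\cdot e_3$. This
contradiction proves that $\sigma_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
By Proposition \ref{prop:equal}, $\O$ is the Gauss image of a critical
catenoid and $u=X\cdot N$ is its support function. So $\O$ is a band around an
equator and $u$ is the rotationally symmetric solution of \cite{AC}.
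\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:catenoid}]
Let $X:\Sigma\to\bar\B$ be an embedded free boundary minimal annulus, with
Gauss map $N$. Its boundary curves are lines of curvature. So its Hopf
differential is real on $\de\Sigma$, and is therefore a constant multiple of
$d\z^2$. The constant is not zero, since a flat free boundary surface is a
disk. Hence there are no umbilics, and $N$ is an immersion.

In the metric induced by $N$, the support function $u=X\cdot N$ satisfies
$X=\nabla u+uN$ and $\Delta u+2u=0$. On $\de\Sigma$ we have $u=0$ and
$|\nabla u|=|X|=1$. The geodesic curvature of the simple spherical curve
$X(\G_j)$ is, up to sign, a principal curvature of the surface, so it never
vanishes. The polar curve $N(\G_j)$ is therefore simple.

It remains to check that $u$ has no interior zero, which is a known
consequence of Theorem \ref{thm:LM}. If $u(q)=0$, then the harmonic function
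$f=X\cdot N(q)$ vanishes at $q$ together with its gradient. So at least four
sectors of alternating sign meet at $q$. Since $\{f>0\}$ is connected, there is
a simple closed curve in $\{f>0\}\cup\{q\}$ that joins two positive sectors. As
$\Sigma$ is planar, this curve separates two negative sectors, contrary to
Theorem \ref{thm:LM}.

After changing the sign of $N$ if necessary, $u>0$ in the interior. We have
obtained a ring solution with $K=1$ and $c_0=c_1=1$, and Proposition
\ref{prop:equal} completes the proof.
\end{proof}

\section{Final Remarks and Open Questions}\label{sec:final}

The counting lemma can be checked on the critical catenoid. Rescale $\z$ and
$\l$ so that $e^\w=\operatorname{sech}y$ on $|y|\le y_0$, where
$t=\tanh y_0=1/y_0$. Then $U=1/4$ and $\psi_+=e^{ik\z}$ with $k^2=\l+1/4$.
Formula \eqref{eq:r} gives $R=r^2$ with
\[
r=e^{4ky_0}\,\frac{k^2-tk+t^2/2-1/4}{k^2+tk+t^2/2-1/4}.
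\]
The zeros of $r$ are at $k\approx0.14$ and $k\approx0.69$, so $Z=4$, $P=s=0$
and $\Theta(e_0)=2\pi$. The edge $k=0$ is low, and $R=1$ has a double solution
at $k=1/2$ and a simple one at $k\approx0.75$. Thus $g=0$, $m=4$, and equality
holds in \eqref{eq:count}. On multiple covers of the catenoid, the last
solution can open into a gap. This is consistent with the immersed examples of
\cite{FHM}, whose boundary curves are not simple.

In the plane, the proof of \eqref{eq:omega} gives $e^{-\w}=|\varphi|^2$ for a
single Floquet solution $\varphi$. So a non-radial Serrin ring with zero
Dirichlet data is the image of a strip under $\int\varphi^{-2}\,d\z$, where
$\varphi$ is a Floquet solution of Lam\'e's equation. What is left of the
question in \cite{CFM} concerns finitely many parameters, and we have not
settled it.

\begin{question}
For each $n\ge2$, do the planar rings in Theorem \ref{thm:rings}(b) form a
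single curve up to similarity, namely the branch found in \cite{ABM}?
\end{question}

The flux balance depends on $u$ vanishing on both boundary curves. For other
constant Dirichlet values, additional boundary terms appear, and we do not
know whether the spectrum remains real.

\begin{question}
Does the conclusion $g\le1$, suitably formulated, hold for every embedded
capillary minimal annulus in $\B$, and for planar Serrin rings with two
different Dirichlet values?
\end{question}

\end{document}
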